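\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\rr}[1]{\mathbf R^{#1}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[2]{\Vert #1\Vert _{#2}}
\newcommand{\nmm}[1]{\Vert #1\Vert}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ex}{\mathbf E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\operatorname{Op}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Dimension-free stability for Lieb's estimates]
{Dimension-free stability for Lieb's entropy and $L^p$ estimates with arbitrary windows}
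\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Lieb's entropy inequality for short-time Fourier transforms is stable, for all signals and all windows, with a constant which is independent of the dimension. That is, there is an absolute constant $c>0$ such that
$$
-\iint |V_gf|^2\log |V_gf|^2\, dxd\xi \ge d+c\, D(f,g)^2
$$
for all unit vectors $f,g\in L^2(\rr d)$, where $D(f,g)$ is the $L^2$ distance to the matched Gaussian pairs. We obtain dimension-free stability of the same kind for Lieb's $L^p$ inequalities for every $1<p<\infty$, find the best constants near the Gaussians, and show that the estimate fails for $p=1$.

We also prove that a small entropy deficit controls the distance to the Gaussians in the Orlicz modulation space $M^\Phi$, with $\Phi (t)\asymp -t^2\log t$ near the origin, and that no smaller space has this property.
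\end{abstract}

\maketitle

\section{Introduction}\label{sec0}

The short-time Fourier transform is a basic tool in signal analysis and in quantum mechanics. For a signal $f$ and a window $g$ in $L^2(\rr d)$ it is given by
$$
V_gf(x,\xi )=\int _{\rr d}f(y)\overline{g(y-x)}e^{-2\pi i\scal y\xi}\, dy .
$$
If $f$ and $g$ are unit vectors, then $|V_gf|^2$ is a probability density. It describes how the energy of a signal is spread over time and frequency, or the outcome of a joint measurement of position and momentum.

The uncertainty principle limits the concentration of this density. Its sharp form is due to Lieb \cite{Lie2}, who proved that unit vectors satisfy
\begin{equation}\label{Eq:Lieb}
\Big (\frac p2\Big )^d\iint |V_gf|^p\, dxd\xi \
\begin{cases}
\le 1, & 2\le p<\infty ,\\
\ge 1, & 1\le p\le 2,
\end{cases}
\end{equation}
and consequently
\begin{equation}\label{Eq:Entropy}
E(f,g)\equiv -\iint |V_gf|^2\log |V_gf|^2\, dxd\xi \ge d.
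\end{equation}
For a Gaussian window, \eqref{Eq:Entropy} is Wehrl's conjecture, settled in \cite{Lie1}. Equality holds for the \emph{matched pairs} $(\psi _1,\psi _2)$. These are the pairs of unit vectors
$$
\psi _j(y)=e^{-\scal {Hy}y+\scal {\zeta _j}y+c_j},\qquad \zeta _j\in \mathbf C^d,\ c_j\in \mathbf C,
$$
with a common complex symmetric matrix $H$ such that $\re H>0$. Lieb stated without proof that there are no other cases of equality in \eqref{Eq:Entropy}. A proof was given recently by Gr{\"o}chenig, Nicola and Shafkulovska \cite{GNS}.

The entropy is sensitive to the topology. Gumber, Rana, Toft and {\"U}ster \cite{GRTU} showed that, for a fixed window in $M^1$, it is discontinuous on $L^2$ but continuous on the Orlicz modulation space $M^\Phi$ with $\Phi (t)=-t^2\log t$ near the origin. In particular, for a Gaussian window, a signal which is close to that Gaussian in $M^\Phi$ has almost minimal entropy. This leads to the converse question. Does almost minimal entropy force both signal and window to be almost Gaussian, and in which norm? Since $d$ is proportional to the number of particles in a quantum system, one would also like an answer which does not deteriorate with $d$.

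When the window is \emph{assumed} to be Gaussian, much is known. The cases of equality were found by Carlen \cite{Car}. Sharp stability estimates are due to G{\'o}mez, Guerra, Ramos and Tilli \cite{GGRT} and to Frank, Nicola and Tilli \cite{FNT}, with constants depending on $d$. These works use that $V_gf$ is then a weighted entire function, which is false for general windows. For $p=4$ the integral in \eqref{Eq:Lieb} has an algebraic structure. It is related to the Gowers $U^3$ norm \cite{EisTao} and to the dimension-free Gaussianity tests in \cite{BCWW,Yag}. For the entropy and for general $p$ we are not aware of any quantitative stability estimate with arbitrary windows, even when $d=1$.

In the first part of the paper we prove such estimates. Let
$$
D(f,g)^2=\inf \big (\nm {f-\psi _1}{L^2}^2+\nm {g-\psi _2}{L^2}^2\big ),
$$
where the infimum is taken over all matched pairs. The next two propositions are contained in our main result, Theorem \ref{Thm:Main}.

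\begin{prop}\label{Prop:Intro1}
There is a constant $c>0$ such that
$$
E(f,g)\ge d+c\, D(f,g)^2
$$
for every $d\ge 1$ and all unit vectors $f,g\in L^2(\rr d)$.
\end{prop}

\begin{prop}\label{Prop:Intro2}
Let $1<p<\infty$ and $p\neq 2$. Then there is a constant $c_p>0$ such that
$$
\Big |1-\Big (\frac p2\Big )^d\iint |V_gf|^p\, dxd\xi \Big |\ge c_p\, D(f,g)^2
$$
for every $d\ge 1$ and all unit vectors $f,g\in L^2(\rr d)$.
\end{prop}

The exponent $2$ is optimal, and Proposition \ref{Prop:Intro2} is false for $p=1$. Theorem \ref{Thm:Main} also gives the best constants near the matched pairs, uniformly in $d$.

The proofs combine an expansion near the extremizers, in the tradition of \cite{BiaEgn}, with a flow which carries an arbitrary pair to their neighbourhood. This way of avoiding compactness arguments was used for the Sobolev inequality in \cite{DEFFL}. Our flow is Eldan's stochastic localization \cite{Eld}, applied to $f$ and $g$ with two Brownian motions of correlation $1-2/p$. In Section \ref{sec2} we show that for this correlation the integral in \eqref{Eq:Lieb} is monotone in mean. For other flow proofs of sharp Fourier and convolution inequalities, see e.{\,}g. \cite{Jan,Leh,QiuXio}. The main difficulty in the expansion is that a perturbation with small $L^2$ norm may have arbitrarily large entropy, or arbitrarily large $L^p$ norm when $p<2$. We control such perturbations by using the flow a second time.

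In the last part of the paper we return to $M^\Phi$. We show that if $E(f,g)-d$ is small, then $f$ and $g$ belong to $M^\Phi$ and are close to a matched pair in that space (Theorem \ref{Thm:Orlicz}). Together with \cite{GRTU}, this identifies $M^\Phi$ as the smallest space in which \eqref{Eq:Entropy} is stable. We also extend Proposition \ref{Prop:Intro1} to mixed states, and deduce stability for the sharp norm bound for Weyl operators with symbols in Lebesgue spaces.

\section{Preliminaries}\label{sec1}

In this section we fix the notation and put a pair of functions into a normal form. For background we refer to \cite{Gro}. Throughout the paper
$$
s=\frac p2,\qquad \rho =1-\frac 2p=1-\frac 1s,\qquad \frac 1p+\frac 1{p'}=1.
$$
We write $\nmm \cdot$ and $(\cdot ,\cdot )$ for the norm and scalar product in $L^2$. \emph{Constants, including those hidden in $O(\cdot )$, never depend on $d$}, except in the proof of Theorem \ref{Thm:Flow} and in the examples showing sharpness.

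\subsection{Ambiguity functions}

For $K\in L^2(\rr {2d})$ let
$$
A_K(x,\xi )=\int K(y+{\textstyle \frac x2},y-{\textstyle \frac x2})e^{-2\pi i\scal y\xi}\, dy ,
$$
and write $A_{f,g}$ when $K=f\otimes \overline g$. Then $|A_{f,g}|=|V_gf|$ and $A_{f,g}(X)=(f,\pi (X)g)$, where
$$
\pi (x,\xi )g(y)=e^{2\pi i\scal {y-x/2}\xi}g(y-x).
$$
The map $K\mapsto A_K$ is unitary (Moyal's identity). We identify a kernel with its operator and let $\nm K{\tr}$ be the trace norm, so that $|A_K|\le \nm K{\tr}$. We also set
$$
\phi (y)=2^{d/4}e^{-\pi |y|^2},\qquad A_0(X)=A_{\phi ,\phi}(X)=e^{-\pi |X|^2/2}.
$$

\subsection{Deficits and distance}

For unit vectors $f$ and $g$ let
$$
\delta _p(f,g)=\frac {1-s^d\nm {V_gf}{L^p}^p}{s-1}\quad (p\neq 2),\qquad \delta _2(f,g)=E(f,g)-d.
$$
These numbers belong to $[0,\infty ]$. Since $|V_gf|\le 1$, monotone convergence gives
\begin{equation}\label{Eq:Limit}
\delta _2(f,g)=\lim _{p\to 2+}\delta _p(f,g).
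\end{equation}
Instead of $D$ we use
$$
\Delta (f,g)=1-\sup |(f,\psi _1)(g,\psi _2)|^2,
$$
with the supremum taken over all matched pairs. This is the squared distance from $f\otimes \overline g$ to the multiples of the kernels $\psi _1\otimes \overline \psi _2$, and $\Delta \le D^2\le 4\Delta$. Normalized Gaussians tend weakly to zero when their parameters leave every compact set, so the supremum is attained. We call a maximizer a \emph{closest pair}.

Both $\delta _p$ and $\Delta$ are unchanged if we apply one metaplectic operator to both functions, or separate operators $\pi (X)$ and phase factors to each of them. These symmetries act transitively on the matched pairs.

\subsection{The Fock space}

Let $z=\sqrt \pi (x-i\xi )$, and let $d\mu _s=s^de^{-s|z|^2}dxd\xi$, which is a probability measure. Set $h_K=A_K/A_0$ and $h_{f,g}=A_{f,g}/A_0$. Then
$$
\nm {h_K}{L^p(\mu _s)}^p=s^d\nm {A_K}{L^p}^p,\qquad h_{g,f}(z)=\overline{h_{f,g}(-z)}.
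$$
The function $h_{f,\phi}$ is the Bargmann transform of $f$, and we denote it by $f(z)$. In this way $L^2(\rr d)$ is identified with the entire functions in $L^2(\mu _1)$, and $\phi$ with the constant $1$. We let $f_k$ be the part of $f(z)$ which is homogeneous of degree $k$, and $D_tf(z)=f(tz)$. By \eqref{Eq:Lieb} and a dilation,
\begin{equation}\label{Eq:Hyper}
\nm f{L^q(\mu _s)}\le \nmm {D_{\sqrt {q/p}}f},\qquad q\ge 2.
\end{equation}

\begin{lemma}\label{Lem:Fock}
Let $p>1$, $a,b\in L^2(\rr d)$, and let $u$ be a polynomial in $z$. Then
\begin{gather}
\nmm {D_{t_1}b\cdot D_{t_2}u}\le \nmm b\, \nmm u,\qquad t_j\in \mathbf R,\ t_1^2+t_2^2=1,
\label{Eq:Product}
\\
\int h_{a,b}\, \overline u\, d\mu _s=(a,D_\rho b\cdot D_{1/s}u).
\label{Eq:Triple}
\end{gather}
\end{lemma}

\begin{proof}
The function $b(t_1z-t_2\zeta )u(t_2z+t_1\zeta )$ has norm $\nmm b\, \nmm u$ in the Fock space over $\mathbf C^{2d}$, and setting $\zeta =0$ is an orthogonal projection. This gives \eqref{Eq:Product}.

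If $a=e^{\alpha \cdot z}$ and $b=e^{\beta \cdot z}$, then
$h_{a,b}=\exp (\alpha \cdot z-\overline \beta \cdot \overline z+\alpha \cdot \overline \beta )$. For $u=e^{\gamma \cdot z}$, both sides of \eqref{Eq:Triple} are then equal to $\exp (\alpha \cdot \overline{(\rho \beta +\gamma /s)})$. Differentiation in the parameters gives \eqref{Eq:Triple} for polynomials $a,b,u$, for every $p>0$. When $p>1$, both sides are continuous in $a$ and $b$, by \eqref{Eq:Product} and the bound $|h_{a,b}|\le \nmm a\, \nmm be^{|z|^2/2}$.
\end{proof}

\begin{defn}
A pair of unit vectors $(f,g)$ is in \emph{normal form} if $f$ and $g$ are positive multiples of $\phi +a$ and $\phi +b$, where
$$
a_0=b_0=a_1=b_1=0,\qquad a_2+b_2=0.
$$
In this case we set $\eta _k^2=\nmm {a_k}^2+\nmm {b_k}^2$, $\eta ^2=\sum \eta _k^2$, and
$$
L=a(z)+\overline{b(-z)},\qquad h=L+h_{a,b},\qquad n=(1+\nmm a^2)(1+\nmm b^2).
$$
\end{defn}

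\begin{lemma}\label{Lem:Normal}
Every pair of unit vectors can be brought to normal form by a symmetry which maps a given closest pair to $(\phi ,\phi )$, up to phase factors. Then $\Delta =1-1/n$, and $\Delta \le \eta ^2\le \Delta /(1-\Delta )$.
\end{lemma}

\begin{proof}
We may assume that $(\phi ,\phi )$ is a closest pair. Compare it with the normalizations of $e^{\alpha \cdot z+q(z)}$ and $e^{\beta \cdot z+q(z)}$, which form a matched pair when $q$ is a small quadratic form. The vanishing of the first variations in $\alpha$, $\beta$ and $q$ gives $a_1=b_1=0$ and $a_2+b_2=0$. The remaining assertions are immediate.
\end{proof}

For a pair in normal form we have $1+h=h_{\phi +a,\phi +b}$. Hence Moyal's identity and \eqref{Eq:Triple} give $\nm h{L^2(\mu _1)}^2=n-1$ and
\begin{equation}\label{Eq:Basic}
(s-1)n^s\delta _p=n^s-\int |1+h|^p\, d\mu _s,\qquad \int h\, d\mu _s=\sum _{k\ge 2}\rho ^k(a_k,b_k).
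\end{equation}
If $s\ge 1$, or if $a$ and $b$ are polynomials, then also
\begin{equation}\label{Eq:LNorms}
\int |L|^2d\mu _s=\sum s^{-k}\eta _k^2,\qquad
2\int (\re L)^2d\mu _s=\sum s^{-k}\nmm {a_k+(-1)^kb_k}^2.
\end{equation}

\section{Monotonicity of the deficits along a random flow}\label{sec2}

In this section we construct a flow of kernels along which $\nm {A_K}{L^p}^p$ is monotone in mean. We then use it to extend \eqref{Eq:Lieb} to trace-class operators. We assume that $1<p<\infty$, so that $|\rho |<1$.

\subsection{The flow}

Let $w_1$ and $w_2$ be probability densities on $\rr d$, each of which is either continuous with compact support or equal to $\phi ^2$. Set
$$
Z_j(t,\beta )=\int e^{2\scal \beta y-2t|y|^2}w_j(y)\, dy,\qquad m_j={\textstyle \frac 12}\nabla _\beta \log Z_j.
$$
Let $B_1$ and $B_2$ be standard Brownian motions in $\rr d$ with cross variation $\rho tI_d$, and let
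$$
d\beta _j=2m_j(t,\beta _j)\, dt+dB_j,\qquad \beta _j(0)=0.
$$
This is the stochastic localization of $w_j$ from \cite{Eld}. The drift is Lipschitz in $\beta$, so $\beta _j$ is a function of $B_j$.

We recall a well-known description of this process (cf. \cite{ElAMon}). Since $Z_j$ solves the backward heat equation, the law of $\beta _j$ on $[0,t]$ has density $Z_j(t,\beta (t))$ with respect to the Wiener measure. By the Cameron--Martin formula, this is the law of $2tY+B(t)$, where $Y$ has density $w_j$ and is independent of the Brownian motion $B$. Hence
$$
Y_j=\lim _{t\to \infty}\beta _j(t)/(2t)
$$
exists almost surely, has density $w_j$, and is a function of $B_j$.

For $K\in C_0^\infty (\rr {2d})$ we now set
$$
K_t(y_1,y_2)=\Gamma _1(t,y_1)\Gamma _2(t,y_2)K(y_1,y_2),\qquad
\Gamma _j(t,y)=\frac {e^{\scal {\beta _j(t)}y-t|y|^2}}{Z_j(t,\beta _j(t))^{1/2}}.
$$
Let $\psi _{j,t}$ be the unit vector which is a positive multiple of $e^{-t|y-\beta _j(t)/(2t)|^2}$. Then $(\psi _{1,t},\psi _{2,t})$ is a matched pair, $\Gamma _j=\psi _{j,t}(\int \psi _{j,t}^2w_j)^{-1/2}$, and $\psi _{j,t}^2$ tends to the point mass at $Y_j$. Therefore, almost surely,
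\begin{equation}\label{Eq:FlowLimit}
\nmm {K_t-\zeta _K\, \psi _{1,t}\otimes \psi _{2,t}}\to 0,\qquad
\zeta _K=\frac {K(Y_1,Y_2)}{\sqrt {w_1(Y_1)w_2(Y_2)}}.
\end{equation}

\begin{thm}\label{Thm:Flow}
Let $I_t=s^d\nm {A_{K_t}}{L^p}^p$ and $I_\infty =|\zeta _K|^p$. Let $\tau$ be an almost surely finite stopping time, or let $\tau =\infty$. Then the following is true:
\begin{enumerate}
\item if $p<2$, then $\Ex I_\tau \le I_0$;
\item if $p>2$ and $\nm {K_t}{\tr}\le 1$ for all $t$, then $\Ex I_\tau \ge I_0$.
\end{enumerate}
\end{thm}

\begin{proof}
It{\^o}'s formula gives
$$
d\Gamma _j=\Gamma _j\scal {y-m_j}{dB_j}-{\textstyle \frac 12}|y-m_j|^2\Gamma _j\, dt .
$$
Let $S$ and $T$ be half the sum and half the difference of $y_1-m_1$ and $y_2-m_2$. The processes $B_\pm =B_1\pm B_2$ are independent, with variance $2(1\pm \rho )t$ in each coordinate, and
$$
dK_t=\big (S\cdot dB_++T\cdot dB_-\big )K_t-\big ((1-\rho )S\cdot S+(1+\rho )T\cdot T\big )K_t\, dt.
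$$
Let $F=A_{K_t}$. On $F$, the operator $T$ acts as multiplication by a real vector function, and $S$ acts as $\frac i{2\pi}\nabla _\xi$ minus a real constant vector. Set
$$
P=|F|^2,\qquad J=\re (\overline FSF),\qquad J'=\im (\overline FSF)=\frac {\nabla _\xi P}{4\pi}.
$$
If $\Theta$ is smooth and $\Theta (0)=0$, then the drift of $\Theta (P)$ is
\begin{multline*}
\Theta '(P)\big (2(1+\rho )|SF|^2-2(1-\rho )\re (\overline F\, S\cdot SF)-4\rho |T|^2P\big )
\\
+4\Theta ''(P)\big ((1+\rho )|J|^2+(1-\rho )|T|^2P^2\big ).
\end{multline*}
An integration by parts in $\xi$ gives
$$
\iint \Theta '\re (\overline F\, S\cdot SF)=\iint \big (\Theta '|SF|^2+2\Theta ''|J'|^2\big ).
$$
Since $|J|^2+|J'|^2=P|SF|^2$, it follows that the drift of $\iint \Theta (P)$ is
\begin{equation}\label{Eq:Drift}
4\iint \big (\rho \Theta '-(1-\rho )P\Theta ''\big )\big (|SF|^2-|T|^2P\big )+8\iint \Theta ''|J|^2 .
\end{equation}
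These computations are legitimate, because $F$ is a smooth function of $(t,\beta _1,\beta _2)$ with values in $\mathscr S(\rr {2d})$.

Choose $\Theta (P)=((P+\ep )^s-\ep ^s)/(s-1)$, where $0<\ep <1$. Then $\Theta ''>0$, and our choice of $\rho$ gives
$$
\rho \Theta '-(1-\rho )P\Theta ''=\ep (P+\ep )^{s-2}.
$$
Hence \eqref{Eq:Drift} is bounded from below by
$$
-4\iint \ep P(P+\ep )^{s-2}|T|^2\ge -4\ep ^{1/4}\iint P^{1/4}(P+1)^{s-1/2}|T|^2 .
$$
This tends to zero with $\ep$, and $\iint \Theta (P)$ tends to $\iint P^s/(s-1)$, both locally uniformly in $(t,\beta _1,\beta _2)$. Thus $I_t/(s-1)$ is a submartingale, when stopped as $(t,\beta _1,\beta _2)$ leaves a compact set.

If $p<2$, then $I_t$ is a non-negative local supermartingale. Each function $|A_{\psi _{1,t},\psi _{2,t}}|$ is $A_0$ composed with a measure preserving affine map, so \eqref{Eq:FlowLimit} and Fatou's lemma give $\liminf I_t\ge I_\infty$. Another application of Fatou's lemma gives (1). In (2) we have $|A_{K_t}|\le 1$ and $\nmm {A_{K_t}}\le 1$. Hence $I_t$ is bounded, $I_t\to I_\infty$ by \eqref{Eq:FlowLimit}, and (2) follows by dominated convergence.
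\end{proof}

\subsection{Lieb's inequality for trace-class operators}

The triangle inequality and \eqref{Eq:Lieb} give $s^d\nm {A_K}{L^p}^p\le \nm K{\tr}^p$ for $p\ge 2$. We need a version which becomes an identity at $p=2$.

\begin{prop}\label{Prop:Trace}
If $p>2$ and $\nm K{\tr}=1$, then
$$
s^d\nm {A_K}{L^p}^p\le \rho +(1-\rho )\nmm K^2.
$$
In particular, every $K$ of rank at most three satisfies
\begin{equation}\label{Eq:Rank}
\nm {h_K}{L^p(\mu _s)}^p\le 23^{s-1}\nmm K^p.
\end{equation}
\end{prop}

\begin{proof}
By density we may assume that $K=\sum _{k=1}^ru_k\otimes \overline v_k$, where $u_k,v_k\in C_0^\infty$ and both Gram matrices are equal to the diagonal matrix $\Sigma$ of singular values. Let $w_1=\sum |u_k|^2$ and $w_2=\sum |v_k|^2$. Then
$$
\nm {K_t}{\tr}\le \sum \nmm {\Gamma _1u_k}\, \nmm {\Gamma _2v_k}\le 1.
$$
Let $\Pi _1$ and $\Pi _2$ be the orthogonal projections in $\mathbf C^r$ onto the vectors $(u_k(Y_1))_k$ and $(v_k(Y_2))_k$. Then $\Ex \Pi _j=\Sigma$ and $|\zeta _K|^2=\tr (\Pi _1\Pi _2)\le 1$. By Theorem \ref{Thm:Flow},
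$$
I_0\le \Ex |\zeta _K|^2=\nmm K^2+\Ex \tr \big ((\Pi _1-\Sigma )(\Pi _2-\Sigma )\big ).
$$
The matrix $\Pi _j-\Sigma$ is a centered function of $B_j$, and is therefore an It{\^o} integral with respect to $B_j$. Its mean squared Hilbert--Schmidt norm is $1-\nmm K^2$. By It{\^o}'s isometry and the Cauchy--Schwarz inequality, the last expectation is at most $\rho (1-\nmm K^2)$. This gives the first estimate.

If the rank is at most three, then $\nm K{\tr}^2\le 3\nmm K^2$. By homogeneity we get \eqref{Eq:Rank} with the constant $3^{s-1}(1+2\rho )\le (3e^2)^{s-1}$.
\end{proof}

\section{Stability for Lieb's inequalities}\label{sec3}

In this section we prove our main result, which is the following. Here
$$
\kappa _p=\min \Big (\frac 6p,\, 2-\frac 2p\Big ),\qquad \text{so that}\quad \kappa _1=0,\quad \kappa _2=1.
$$

\begin{thm}\label{Thm:Main}
Let $1<p<\infty$. Then the following is true for unit vectors $f,g\in L^2(\rr d)$:
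\begin{enumerate}
\item there is a constant $c_p>0$, independent of $d$, $f$ and $g$, such that
$$
\delta _p(f,g)\ge c_p\Delta (f,g);
$$
\item for every $\ep >0$ there is a constant $\Delta _0>0$, independent of $d$, $f$ and $g$, such that
$$
\delta _p(f,g)\ge (\kappa _p-\ep )\Delta (f,g)\quad \text{when}\quad \Delta (f,g)<\Delta _0;
$$
\item in every dimension there are pairs such that $\Delta \to 0+$ and $\delta _p/\Delta \to \kappa _p$. This also holds for $p=1$.
\end{enumerate}
For every $p_0<\infty$, the constants in {\rm (1)} and {\rm (2)} can be chosen independent of $p\in [2,p_0]$.
\end{thm}

The proof requires local estimates, which are of different nature for $p\ge 2$ and $p<2$. We begin with the quadratic form which is common to both.

\subsection{The second variation}

For a pair in normal form and $k\ge 2$, let
$$
Q_k=\alpha _k\eta _k^2-2\gamma _k\re (a_k,b_k),\qquad
\alpha _k=\sum _{j=0}^{k-2}s^{-j},\quad \gamma _k=\rho ^{k-1}-(-s)^{1-k}.
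$$
If $a$ and $b$ are polynomials, then \eqref{Eq:Basic} and \eqref{Eq:LNorms} give
\begin{equation}\label{Eq:Hessian}
p\re \int h\, d\mu _s+\int \big (s|L|^2+2s(s-1)(\re L)^2\big )d\mu _s-s\eta ^2=(1-s)\sum Q_k.
\end{equation}
The integrand in the second term is the quadratic part of $|1+L|^p$.

\begin{lemma}\label{Lem:Gap}
Let $p\ge 1$. Then $Q_k\ge \kappa _p\eta _k^2$ for all $k\ge 2$. Equality holds for $k=3$ when $b_3=\pm a_3$, with a suitable sign.
\end{lemma}

\begin{proof}
Let $t=1/s=1-\rho$. Since $b_2=-a_2$, we have $Q_2=2\eta _2^2$. Next,
$$
\alpha _3-|\gamma _3|=1+t-|1-2t|=\min (3t,2-t)=\kappa _p.
$$
Let $k\ge 4$. If $t\le 1$, then
$$
\alpha _k-|\gamma _k|\ge 1+t+t^2-\rho ^3-t^3=2t(2-t)\ge \kappa _p.
$$
If $1<t\le 2$, then the formula $\gamma _k=\sum _{j=0}^{k-2}(-t)^j\rho ^{k-2-j}$ gives $\alpha _k-|\gamma _k|\ge 1-|\rho |=2-t$.
\end{proof}

\subsection{Local estimates for $p\ge 2$}

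The point of the next result is that the constants stay bounded as $p\to 2+$.

\begin{prop}\label{Prop:LocalLarge}
Let $p_0>2$. There are constants $C,\eta _0>0$, depending only on $p_0$, such that every pair in normal form with $0<\eta \le \eta _0$ satisfies
$$
\delta _p\ge \Big (\kappa _p-\frac C{\log (1/\eta )}\Big )\eta ^2,\qquad 2\le p\le p_0.
$$
\end{prop}

By \eqref{Eq:Limit} we may assume that $2<p\le p_0$. In this subsection constants depend only on $p_0$. Let
$$
\lambda _0=\frac 1{s-1},\qquad \ell (y)=\frac {y^{s-1}-1}{s-1},\qquad \nu _k=\frac {1-s^{-k}}\rho =\sum _{j=0}^{k-1}s^{-j}.
$$
For $y\ge 1$ and $\Lambda \ge 0$ we have
\begin{equation}\label{Eq:Ell}
\ell (y)\le y^{s-1}\min (\log y,\lambda _0),\qquad \ell (e^\Lambda y)\ge \ell (y)+\Lambda y^{s-1}.
\end{equation}
Bernoulli's inequality gives $\nu _k\ge \frac 12\min (k,\lambda _0)$. We need the following variant of Feissner's higher order logarithmic Sobolev inequality \cite{Fei}.

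\begin{lemma}\label{Lem:Weighted}
Let $\theta \ge 1$ be a function such that $\int \theta ^sd\mu _s\le 5^s$, and let $u\in L^2(\rr d)$ satisfy $u_0=0$. Then
$$
\int \theta ^{s-1}\min (\log \theta ,\lambda _0)^2|u(z)|^2d\mu _s\le C\sum \nu _k^2\nmm {u_k}^2.
$$
\end{lemma}

\begin{proof}
Let $\Omega _\lambda =\{ \theta >e^\lambda \}$, so that $\mu _s(\Omega _\lambda )\le 5^se^{-s\lambda}$. The left-hand side equals
$$
\int _0^{\lambda _0}2\lambda \int _{\Omega _\lambda}\theta ^{s-1}|u|^2\, d\mu _s\, d\lambda .
$$
Write $u=u'+u''$, where $u'=\sum _{k\le \lambda /2}u_k$. H{\"o}lder's inequality and \eqref{Eq:Hyper} give
\begin{align*}
\int \theta ^{s-1}|u''|^2d\mu _s&\le C\nm {u''}{L^p(\mu _s)}^2\le C\sum _{k>\lambda /2}\nmm {u_k}^2,
\\
\int _{\Omega _\lambda}\theta ^{s-1}|u'|^2d\mu _s&\le C\mu _s(\Omega _\lambda )^{1/p}\nm {u'}{L^{2p}(\mu _s)}^2\le C(2/e)^{\lambda /2}\nmm u^2.
\end{align*}
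Integration in $\lambda$ gives the bound $C\sum (1+\min (2k,\lambda _0)^2)\nmm {u_k}^2$. Since $\nu _k\ge 1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:LocalLarge}]
\emph{Step 1: A lower bound for the deficit.} For $w\in \mathbf C$ and $R=|1+w|^2$, let
$$
\cE (w)=\frac {R^s-1-s(R-1)}{s-1}=R\, \ell (R)-R+1.
$$
On $L^2(\mu _1)$ consider the Hermitian form
$$
\cN (F,G)=\frac 1\rho \Big (\int F\overline G\, d\mu _1-\int F\overline G\, d\mu _s\Big ),\qquad \cN (F)=\cN (F,F).
$$
By \eqref{Eq:Basic} and the inequality $n^s\ge 1+s\nm h{L^2(\mu _1)}^2$,
\begin{equation}\label{Eq:Start}
n^s\delta _p\ge \cN (h)-\frac 2\rho \re \int h\, d\mu _s-\int \cE (h)\, d\mu _s.
\end{equation}

For $|w|\le \frac 12$ we have $\cE (w)=2s(\re w)^2+O(|w|^3)$. For all $w$ we claim that
\begin{equation}\label{Eq:EGlobal}
\cE (w)\le |w|^2\ell \big (C_1(1+|w|^2)\big )
\end{equation}
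with some $C_1>1$. If $|w|\le 2$, then $\cE (w)\le C|w|^2$, and it suffices to use $\ell \ge \log$. If $|w|>2$ and $y=(1+|w|)^2$, then $y\le |w|^2(1+3/|w|)$ and $\log y\le 2|w|$. Hence \eqref{Eq:Ell} gives
$$
\cE (w)\le y\, \ell (y)\le |w|^2(\ell (y)+6y^{s-1})\le |w|^2\ell (e^6y),
$$
which proves the claim.

On the set $\Omega =\{ |h|^2>\eta \}$ let $y=C_1(1+|h|^2)$ and $\theta =|h|^2/\eta ^2$. Outside $\Omega$ let $y=\theta =1$. Then
\begin{equation}\label{Eq:EBound}
\cE (h)\le 2s(\re h)^2+C\eta ^{1/2}|h|^2+\ell (y)|h|^2.
\end{equation}
By \eqref{Eq:Lieb} we have $\nm {h_{a,b}}{L^p(\mu _s)}\le \eta ^2$ and $\nm h{L^p(\mu _s)}\le 2\eta$. In particular $\int \theta ^sd\mu _s\le 5^s$. On $\Omega$ we have $\theta \ge e^\Lambda y$, where $\Lambda =\log (1/(2C_1\eta ))$ is positive for small $\eta$.

\emph{Step 2: The last term in \eqref{Eq:EBound}.} Let $H=h_K$, where $K$ has rank at most three. By H{\"o}lder's inequality and \eqref{Eq:Rank},
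$$
\int \theta ^{s-1}|H|^2d\mu _s\le 115^{s-1}\nmm K^2 .
$$
Equivalently, $\int \ell (\theta )|H|^2d\mu _s\le s^{-1}\cN (H)+\ell (115)\nmm K^2$. The left-hand side is non-negative, so we may multiply the right-hand side by $s$. Thus
\begin{equation}\label{Eq:Form}
\int \ell (\theta )|H|^2d\mu _s\le \cN (H)+M\nmm K^2
\end{equation}
for some $M\ge 4$ depending only on $p_0$.

We apply this after subtracting a regularized linear part from $h$. Let
$$
t_k=\min (1,M/\nu _k),\quad a'=\sum t_ka_k,\quad b'=\sum t_kb_k,\quad G=a'(z)+\overline{b'(-z)}.
$$
Then $H=h-G$ corresponds to the kernel
$$
K=(a-a')\otimes \phi +\phi \otimes \overline{(b-b')}+a\otimes \overline b,\qquad
\nmm K^2=\sum (1-t_k)^2\eta _k^2+O(\eta ^4).
$$
On $\Omega$, the Cauchy--Schwarz inequality and \eqref{Eq:Ell} give
\begin{align*}
\ell (y)|h|^2&\le \ell (\theta )|H|^2+\frac {\ell (y)\ell (\theta )}{\ell (\theta )-\ell (y)}|G|^2
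\\
&\le \ell (\theta )|H|^2+\Lambda ^{-1}\theta ^{s-1}\min (\log \theta ,\lambda _0)^2|G|^2.
\end{align*}
Since $\nu _kt_k\le M$, it follows from \eqref{Eq:Form} and Lemma \ref{Lem:Weighted} that
\begin{equation}\label{Eq:Tail}
\int \ell (y)|h|^2d\mu _s\le \cN (H)+M\nmm K^2+C\eta ^2/\Lambda .
\end{equation}

\emph{Step 3: Comparison of $\cN (h)$ and $\cN (H)$.} For $s>1$, Lemma \ref{Lem:Fock} extends by continuity to all $u\in L^2$. Since $\rho +1/s=1$ and $b_0=b_1=0$, it gives
$$
\Big |\int h_{a,b}\overline{a'}\, d\mu _s\Big |\le \nmm a\, \nmm {D_{\sqrt \rho}b}\, \nmm {a'}\le \rho \eta ^3 .
$$
The corresponding integral with respect to $\mu _1$ vanishes by Moyal's identity. By symmetry the same estimates hold for the other term in $G$. Hence $\cN (h_{a,b},G)=O(\eta ^3)$, and
$$
\cN (h)-\cN (H)=2\re \cN (h,G)-\cN (G)=\sum \nu _k(2t_k-t_k^2)\eta _k^2+O(\eta ^3).
$$
We have $\nu _k(2t_k-t_k^2)-M(1-t_k)^2\ge \min (\nu _k,M)$. Together with \eqref{Eq:Tail}, this gives
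$$
\cN (h)-\int \ell (y)|h|^2d\mu _s\ge \sum \min (\nu _k,M)\eta _k^2-C\eta ^2/\Lambda .
$$

We insert this and \eqref{Eq:EBound} into \eqref{Eq:Start}, and use \eqref{Eq:Basic} and \eqref{Eq:LNorms}. Replacing $(\re h)^2$ by $(\re L)^2$ costs $O(\eta ^3)$, and we obtain
$$
n^s\delta _p\ge \sum _{k\ge 2}\Big (\big (\min (\nu _k,M)-s^{1-k}\big )\eta _k^2-2\gamma _k\re (a_k,b_k)\Big )-C\eta ^2/\Lambda .
$$
If $\nu _k\le M$, then the term of index $k$ is $Q_k$. Otherwise it is at least $(M-2)\eta _k^2\ge \kappa _p\eta _k^2$, because $|\gamma _k|\le 1$. The proposition now follows from Lemma \ref{Lem:Gap} and $n^s=1+O(\eta ^2)$.
\end{proof}

\subsection{Local estimates for $p<2$}

In this subsection $1<p<2$, and constants may depend on $p$.

\begin{prop}\label{Prop:LocalSmall}
For every $\ep >0$ there is a constant $\eta _0>0$, depending only on $p$ and $\ep$, such that every pair of Schwartz functions in normal form with $\eta \le \eta _0$ satisfies $\delta _p\ge (\kappa _p-\ep )\eta ^2$.
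\end{prop}

The main step is to show that, if the deficit is $O(\eta ^2)$, then almost all of $a$ and $b$ has bounded degree. For this we return to functions on $\rr d$. Set $\widetilde a=a/\phi$ and $\widetilde b=b/\phi$. Under this identification, the decomposition $a=\sum a_k$ is the Hermite expansion of $\widetilde a$ in $L^2(\phi ^2dy)$. Thus $D_r$, $0<r<1$, becomes the Ornstein--Uhlenbeck operator, which is a contraction on $L^\infty$.

Let $\gamma$ be the Gaussian law of $(y_1,y_2)$ with marginal densities $\phi ^2$ and correlation $\rho$. Under $\gamma$, the variables $x=y_1-y_2$ and $y=(y_1+y_2)/2$ are independent. Their densities are proportional to $e^{-s\pi |x|^2}$ and $e^{-2\pi p'|y|^2}$. Consider the map
$$
\mathcal B:h_K\mapsto K/(\phi \otimes \phi ).
$$
Beckner's theorem \cite{Bec} says that the quotient $\nm {\widehat F}{L^{p'}}/\nm F{L^p}$ is maximal for real Gaussians. If we apply it in the $\xi$ variable for fixed $x$, we find that $\mathcal B$ is a contraction from $L^p$ in $\xi$ to $L^{p'}$ in $y$, with respect to the Gaussian marginals of $\mu _s$ and $\gamma$. In particular,
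\begin{equation}\label{Eq:Beckner}
\nm {\mathcal BF}{L^1(\gamma )}\le \nm F{L^p(\mu _s)},\qquad \nm {\mathcal BF}{L^{p'}(\gamma )}\le \nm F{L^\infty}.
\end{equation}

Testing on exponentials shows that $\mathcal B$ maps a normalized Hermite polynomial of degree $k$ in $\xi$ to $(i\sqrt {p-1})^k$ times the corresponding one in $y$. When all variables are scaled to unit variance, we have $y_1=x/\sqrt p+y/\sqrt {p'}$. By the addition formula for Hermite polynomials it follows that
\begin{equation}\label{Eq:Mehler}
\Big |\int \mathcal BF\, \overline{\chi (y_1)}\, d\gamma \Big |\le \nm F{L^2(\mu _s)}\nm {D_{r_0}\chi}{L^2(\phi ^2dy)},
\qquad r_0^2=\frac 1p+\frac {p-1}{p'}<1.
\end{equation}

\begin{lemma}\label{Lem:Degree}
Let $C_0>0$ and $0<\ep <1$. Suppose that a pair of Schwartz functions in normal form satisfies
\begin{equation}\label{Eq:Hyp}
\int \min (|h|^2,|h|^p)\, d\mu _s\le C_0\eta ^2,
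\end{equation}
and that $\eta$ is small enough, depending only on $p$, $C_0$ and $\ep$. Then $\sum _{k>1/\ep}\eta _k^2\le C\ep \eta ^2$, where $C$ depends only on $p$ and $C_0$.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider $a$.

\emph{Step 1: Large values of $\widetilde a$.} We prove that, for some $\Lambda \ge 16$ depending only on $p$, $C_0$ and $\ep$,
\begin{equation}\label{Eq:Spike}
\int _{|\widetilde a|>\Lambda \eta}|a(y)|^2dy\le C\ep ^2\eta ^2.
\end{equation}
If $\lambda \eta \le 1$, then \eqref{Eq:Hyp} gives $\int _{|h|>\lambda \eta}|h|^pd\mu _s\le C_0\lambda ^{p-2}\eta ^p$. Hence, for $\lambda$ large enough, we can write $h=h_1+h_2$ with
$$
h_1\in C_0^\infty ,\qquad |h_1|\le \lambda \eta ,\qquad \nm {h_2}{L^p(\mu _s)}\le \ep \eta .
$$
Both $h_j$ come from Schwartz kernels, and the functions $k_j=\mathcal Bh_j$ satisfy
\begin{equation}\label{Eq:Kernel}
k_1+k_2=\mathcal Bh=\widetilde a(y_1)+\overline{\widetilde b(y_2)}+\widetilde a(y_1)\overline{\widetilde b(y_2)}.
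\end{equation}

Let $0\le \varphi \le 1$ be continuous, with compact support in $\{ |\widetilde a|>\Lambda \eta \}$, and suppose that $\sigma ^2=\int \varphi |a|^2dy>0$. It suffices to prove $\sigma \le C\ep \eta$. We run the flow in Section \ref{sec2} with $w_1=\varphi |a|^2/\sigma ^2$ and $w_2=\phi ^2$, and set
$$
Y=(Y_1,Y_2),\qquad \omega =w_1(Y_1)/\phi (Y_1)^2\le |\widetilde a(Y_1)|^2/\sigma ^2.
$$
For $\tau =\infty$, Theorem \ref{Thm:Flow} (1) extends to Schwartz kernels by approximation. It gives
\begin{equation}\label{Eq:k2}
\Ex \big (|k_2(Y)|^p\omega ^{-p/2}\big )\le (\ep \eta )^p.
\end{equation}

To estimate $k_1(Y)$, let $Z_0$ and $m_0$ belong to the density $\phi ^2$, and let $U=2(m_1-m_0)(t,\beta _1)$. It{\^o}'s formula gives
$$
\log \frac {Z_1}{Z_0}(t,\beta _1)=\int _0^t\scal U{dB_1}+\frac 12\int _0^t|U|^2dt .
$$
The left-hand side tends to $\log \omega$. Hence $\mathcal U=\int _0^\infty |U|^2dt$ is almost surely finite. Set
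$$
B^*=\frac {B_1-\rho B_2}{1-\rho ^2},\qquad
\mathcal D=\exp \Big (-\int _0^\infty \scal U{dB^*}-\frac {\mathcal U}{2(1-\rho ^2)}\Big ).
$$
By Girsanov's theorem, the weight $\mathcal D$ removes the drift $U$ from $\beta _1$ and adds no drift to $\beta _2$. It therefore gives the flow with $w_1=w_2=\phi ^2$. For that flow $Y_j=\int _0^\infty (2t+2\pi )^{-1}dB_j$, so $Y$ has law $\gamma$. We apply the theorem with $U$ stopped when $\int |U|^2dt$ reaches a given level, and let the level tend to infinity. By \eqref{Eq:Beckner} we obtain
\begin{equation}\label{Eq:k1}
\Ex \big (\mathcal D|k_1(Y)|^{p'}\big )\le \int |k_1|^{p'}d\gamma \le (\lambda \eta )^{p'}.
\end{equation}
Fix $\vartheta \in (p/4,1/2)$. Since $1-\rho ^2=4/(pp')$, we have
$$
\log \big (\mathcal D^{-1/p'}\omega ^{-\vartheta}\big )=\int _0^\infty \scal U{d(B^*/p'-\vartheta B_1)}-\Big (\frac \vartheta 2-\frac p8\Big )\mathcal U .
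$$
This is a continuous local martingale minus a positive multiple of its quadratic variation. By the exponential martingale inequality, it is bounded above by a constant depending only on $p$, with probability at least $9/10$.

We combine this with Markov's inequality, applied to \eqref{Eq:k2}, \eqref{Eq:k1} and $\Ex |\widetilde b(Y_2)|^2\le \eta ^2$. With positive probability we get
$$
|k_1(Y)|\le C\lambda \eta \, \omega ^\vartheta ,\qquad |k_2(Y)|\le C\ep \eta \, \omega ^{1/2},\qquad |\widetilde b(Y_2)|\le 4\eta .
$$
Since $|\widetilde a(Y_1)|>\Lambda \eta$, the modulus of \eqref{Eq:Kernel} at such a point $Y$ is at least $|\widetilde a(Y_1)|/2$, provided $\eta \le 1/16$. Division by $|\widetilde a(Y_1)|$ gives
$$
\frac 12\le C\lambda \Lambda ^{2\vartheta -1}\Big (\frac \eta \sigma \Big )^{2\vartheta}+C\, \frac {\ep \eta}\sigma .
$$
Choose $\Lambda$ so large that $\lambda \Lambda ^{2\vartheta -1}\le \ep ^{2\vartheta}$. Then $\sigma \le C\ep \eta$, which proves \eqref{Eq:Spike}.

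\emph{Step 2: High degrees.} Let $a^\flat$ be equal to $\widetilde a$ where $|\widetilde a|\le \Lambda \eta$, and zero elsewhere. Set $\chi =a^\flat -D_{1-\ep}a^\flat$. Then $|\chi |\le 2\Lambda \eta$, and
$$
\nm {D_r\chi}{L^2(\phi ^2dy)}\le \eta \sup _k|r|^k(1-(1-\ep )^k)\le C_r\ep \eta ,\qquad |r|<1.
$$
We estimate $\mathcal J=\int \mathcal Bh\, \overline{\chi (y_1)}\, d\gamma$ in two ways. First we split $h$ at the level $|h|=1$. Then \eqref{Eq:Hyp}, \eqref{Eq:Mehler} and \eqref{Eq:Beckner} give
$$
|\mathcal J|\le C\ep \eta ^2+C\Lambda \eta ^{1+2/p}.
$$
Next we use \eqref{Eq:Kernel}. Its second term contributes at most $\eta \nmm {D_\rho \chi}\le C\ep \eta ^2$, and its third term at most $2\Lambda \eta ^3$. By \eqref{Eq:Spike}, the first term contributes
$$
\sum (1-(1-\ep )^k)\nmm {a_k}^2+O(\ep \eta ^2).
$$
Since $1-(1-\ep )^k\ge \frac 12$ for $k>1/\ep$, the lemma follows when $\eta$ is small.
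\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:LocalSmall}]
We may assume that $\delta _p\le 2\eta ^2$. The function
$$
\Theta (w)=|1+w|^p-1-p\re w
$$
is convex, and $\Theta (w)\ge c\min (|w|^2,|w|^p)$. By \eqref{Eq:Basic},
\begin{equation}\label{Eq:SmallP}
(1-s)n^s\delta _p=\int \Theta (h)\, d\mu _s+p\re \int h\, d\mu _s-s\eta ^2+O(\eta ^4).
\end{equation}
Hence \eqref{Eq:Hyp} holds with $C_0$ depending only on $p$, and $\nm h{L^p(\mu _s)}\le C\eta$.

Let $L'$ be the part of $L$ of degree at most $1/\ep$. By \eqref{Eq:Hyper} we have $\nm {L'}{L^q(\mu _s)}\le C_{q,\ep}\eta$ for $q<\infty$. The gradient of $\Theta$ is $pw+p(p-2)\re w+O(|w|^2)$ on all of $\mathbf C$. With $G=pL'+p(p-2)\re L'$, convexity therefore gives
$$
\Theta (h)\ge \Theta (L')+\re \big ((h-L')\overline G\big )-C|L'|^2|h-L'|.
$$
By H{\"o}lder's inequality, the last term has integral $O_\ep (\eta ^3)$. By rotation invariance we have $\int (L-L')\overline G\, d\mu _s=0$, and Lemma \ref{Lem:Fock} gives $\int h_{a,b}\overline G\, d\mu _s=O_\ep (\eta ^3)$. Finally,
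$$
\Theta (L')=s|L'|^2+2s(s-1)(\re L')^2+O(|L'|^3).
$$
We insert these estimates into \eqref{Eq:SmallP}, and use \eqref{Eq:Hessian} for the degrees $k\le 1/\ep$. This gives
$$
n^s\delta _p\ge \sum _{k\le 1/\ep}Q_k-C\sum _{k>1/\ep}\eta _k^2-C_\ep \eta ^3.
$$
By Lemmas \ref{Lem:Gap} and \ref{Lem:Degree}, we get $\delta _p\ge (\kappa _p-C\ep )\eta ^2$ for small $\eta$. Since $\ep$ is arbitrary, the proposition follows.
\end{proof}

\subsection{From local to global estimates}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By \eqref{Eq:Limit} it suffices to prove (1) and (2) for $p\neq 2$, with constants which are uniform for $2<p\le p_0$.

We may also assume that $f,g\in C_0^\infty$. For $p>2$ this follows from the continuity of $\delta _p$ and $\Delta$ on $L^2$. For $p<2$ we may suppose that $A_{f,g}\in L^p$. Apply the operator $\int k(X)\pi (X)\, dX$ to both functions, where $k$ runs through a Gaussian approximate identity. This gives Schwartz functions which converge to $f$ and $g$ in $L^2$. The map $(X,X')\mapsto A_{\pi (X)f,\pi (X')g}$ is bounded and continuous with values in $L^p$, so the ambiguity functions converge in $L^p$. It remains to cut off and normalize.

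Assertion (2) now follows from Lemma \ref{Lem:Normal} and Propositions \ref{Prop:LocalLarge} and \ref{Prop:LocalSmall}, because the symmetries preserve the Schwartz space.

In particular there is a constant $\Delta _1\in (0,1)$, independent of $d$, such that $\delta _p\ge \frac 12\kappa _p\Delta$ when $\Delta \le \Delta _1$. Suppose instead that $\Delta (f,g)>\Delta _1$. Run the flow with $w_1=|f|^2$, $w_2=|g|^2$ and $K=f\otimes \overline g$. Then $K_t=f_t\otimes \overline g_t$, where $f_t=\Gamma _1f$ and $g_t=\Gamma _2g$ are unit vectors. The process $\Delta (f_t,g_t)$ is continuous, and tends to zero by \eqref{Eq:FlowLimit}. The first time $\tau$ at which it equals $\Delta _1$ is therefore almost surely finite. Theorem \ref{Thm:Flow} gives
$$
\delta _p(f,g)\ge \Ex \, \delta _p(f_\tau ,g_\tau )\ge {\textstyle \frac 12}\kappa _p\Delta _1\ge {\textstyle \frac 12}\kappa _p\Delta _1\, \Delta (f,g).
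$$
This proves (1).

For (3), let $a=tz_1^3$ and $b=\pm tz_1^3$, with the sign in Lemma \ref{Lem:Gap}, and let $t\to 0$. Then $h$ is a polynomial in $z$ and $\overline z$. Taylor's formula, \eqref{Eq:Basic} and \eqref{Eq:Hessian} give $\delta _p=Q_3+O(t^3)$ for $p\ge 1$, $p\neq 2$. For $p=2$, the expansion of the entropy gives in the same way
$$
\delta _2=\int \big (|L|^2(|z|^2-d)-2(\re L)^2\big )d\mu _1+O(t^3)=Q_3+O(t^3).
$$
Up to phase factors, the closest pairs tend to $(\phi ,\phi )$. They are thus normalizations of $e^{u_1}$ and $e^{u_2}$, where $u_j$ are small polynomials of degree at most two without constant terms. We have
$$
\frac {|(\phi +a,e^{u_1})|^2}{\nmm {e^{u_1}}^2}=1-(1+o(1))\nmm {u_1}^2,
$$
and similarly for $b$ and $u_2$. Hence $u_1=u_2=0$ for small $t$. Consequently $\Delta =\eta ^2+O(\eta ^4)$, and (3) follows.
\end{proof}

\begin{rem}
By (3), the exponent of the distance in (1) and the constant $\kappa _p$ in (2) are optimal, and (1) fails for $p=1$. It also follows that the best constant in Proposition \ref{Prop:Intro2} has the exact order $p-2$ as $p\to 2+$. The constants in (1) can in principle be computed from the proof. We have not determined their best values, nor their order as $p\to 1$, $p\to 2-$ or $p\to \infty$.
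\end{rem}

\section{Orlicz modulation spaces, mixed states and pseudo-differential operators}\label{sec4}

In this section we strengthen the norm in the entropy estimate. We then deduce two further consequences of Theorem \ref{Thm:Main}.

\subsection{The optimal space for stability of the entropy}

Let
\begin{equation}\label{Eq:Young}
\Phi _\tau (t)=t^2-(t-\tau )_+^2,\qquad
\Phi (t)=\int _0^1\Phi _\tau (t)\, \frac {d\tau}\tau =
\begin{cases}
t^2(\frac 32-\log t), & t\le 1,\\
2t-\frac 12, & t\ge 1.
\end{cases}
\end{equation}
Then $\Phi$ is a Young function. We let $\nm F{L^\Phi}$ be the infimum of all $\lambda >0$ such that $\iint \Phi (|F|/\lambda )\le 1$. The space $M^\Phi (\rr d)$ consists of all $f$ such that $V_\phi f\in L^\Phi$. It is unchanged if $\phi$ is replaced by another Gaussian. It agrees with the space in \cite{GRTU}, since only the order of $\Phi$ near the origin matters.

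\begin{thm}\label{Thm:Orlicz}
There are absolute constants $\delta _0,C>0$ with the following property. Let $f,g\in L^2(\rr d)$ be unit vectors such that $\delta _2(f,g)\le \delta _0$, and let $(\psi _1,\psi _2)$ be a closest pair. Then $f,g\in M^\Phi (\rr d)$, and
$$
\nm {V_{\psi _1}(f-(f,\psi _1)\psi _1)}{L^\Phi}^2+\nm {V_{\psi _2}(g-(g,\psi _2)\psi _2)}{L^\Phi}^2\le Cd\, \delta _2(f,g).
$$
\end{thm}

\begin{proof}
We use the normal form in Lemma \ref{Lem:Normal}, and may assume that $\eta >0$. By Theorem \ref{Thm:Main} we have $\eta ^2\le C\delta _2\le 1$ if $\delta _0$ is small. By symmetry it suffices to prove $\nm {V_\phi a}{L^\Phi}^2\le Cd\, \delta _2$.

Let $\cE$ be as in the proof of Proposition \ref{Prop:LocalLarge}, with $s=1$ and $\ell =\log$. The second formula in \eqref{Eq:Basic} and its derivative at $s=1$ give $\int h\, d\mu _1=\int h|z|^2d\mu _1=0$. Since $n|V_gf|^2=|1+h|^2e^{-|z|^2}$, we obtain
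\begin{align*}
\int \big (|h|^2|z|^2-\cE (h)\big )d\mu _1&=nE(f,g)-d-(n\log n-n+1)
\\
&\le n\delta _2+(n-1)d .
\end{align*}
By letting $s\to 1$ in \eqref{Eq:EGlobal}, we get
$$
\cE (h)\le |h|^2\log \big (|h|^2/(4\eta ^2)\big )+C(|h|^2+\eta ^2).
$$
The function $G=A_0h/(2\eta )$ satisfies $|G|\le 1$ and $\nmm G\le 1$. The last two estimates show that
$$
\iint \Phi (|G|)\le C(d+\delta _2/\eta ^2).
$$

Let $\Pi$ be the orthogonal projection of $L^2(\rr {2d})$ onto $\{ A_{u,\phi}\, ;\, u\in L^2\}$. Then $\Pi G=A_{a,\phi}/(2\eta )$. The kernel of $\Pi$ has modulus $A_0(X-X')$, so $\Pi$ has norm at most $2^d$ on $L^1$. Since
$$
\iint \Phi _\tau (|F|)=\min _{F=F_1+F_2}\big (2\tau \nm {F_1}{L^1}+\nmm {F_2}^2\big ),
$$
we get $\iint \Phi _\tau (|\Pi G|)\le \iint \Phi _{2^d\tau}(|G|)$. By \eqref{Eq:Young},
$$
\iint \Phi (|\Pi G|)\le \iint \Phi (|G|)+d\log 2\le B,\qquad B=C(d+\delta _2/\eta ^2)\ge 1.
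$$
For $t\le 1\le \lambda$ we have $\lambda ^2\Phi (t/\lambda )=\Phi (t)+t^2\log \lambda$. The choice $\lambda ^2=2B$ gives $\nm {\Pi G}{L^\Phi}^2\le 2B$. Hence $\nm {V_\phi a}{L^\Phi}^2\le 8B\eta ^2\le Cd\, \delta _2$.
\end{proof}

\begin{rem}
No smaller linear space can replace $M^\Phi$ in Theorem \ref{Thm:Orlicz}. Indeed, let $u\in M^\Phi$ and let $f$ be the normalization of $\phi +tu$. The continuity of the entropy on $M^\Phi$, proved in \cite{GRTU}, gives $\delta _2(f,\phi )\le \delta _0$ for all small $t$.

The factor $d$ is also necessary, and comes from the normalization of the Orlicz norm. In fact, \eqref{Eq:Entropy} gives $\nm {V_\phi u}{L^\Phi}^2\ge \frac d2\nmm u^2$, and we may apply this to the pairs in Theorem \ref{Thm:Main} (3).
\end{rem}

\subsection{Mixed states}

Let $S_1$ and $S_2$ be non-negative operators on $L^2(\rr d)$ with trace one. The analogue of $|V_gf|^2$ is the probability density
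$$
P(X)=\tr \big (S_1\pi (X)S_2\pi (X)^*\big ).
$$
When $S_2$ is the projection onto $\phi$, this is the Husimi function of $S_1$, which is the case treated in \cite{FNT}.

\begin{thm}\label{Thm:Mixed}
There is an absolute constant $c>0$ such that
$$
-\iint P\log P\, dxd\xi \ge d+c\inf \big (2-(S_1\psi _1,\psi _1)-(S_2\psi _2,\psi _2)\big ),
$$
where the infimum is taken over all matched pairs.
\end{thm}

\begin{proof}
Let $d+\delta <\infty$ be the left-hand side. Let $f$ and $g$ be independent random unit eigenvectors of $S_1$ and $S_2$, chosen with the eigenvalues as probabilities. Then $P=\Ex |V_gf|^2$, and
$$
\delta =\Ex \, \delta _2(f,g)+\Ex \iint |V_gf|^2\log \frac {|V_gf|^2}P .
$$
Relative entropy dominates the squared $L^2$ distance between the square roots of the densities. By Theorem \ref{Thm:Main} we therefore have
$$
\Ex \, e(f,g)^2\le C\delta ,\qquad e(f,g)=\Delta (f,g)^{1/2}+\big \Vert |V_gf|-\sqrt P\big \Vert .
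$$

Let $(f',g')$ be an independent copy of $(f,g)$, with closest pair $(\psi _1,\psi _2)$, and set $\ep =e(f,g')+e(f',g')$. We write $u\approx v$ when $\nmm {u-e^{it}v}\le C\ep$ for some real $t$. A closest pair for $(f,g')$ has the form $(\pi (X')\chi ,\chi )$, up to a phase factor, and $\chi \approx g'\approx \psi _2$. Hence $f\approx \pi (X)\psi _1$ for some $X$. By Moyal's identity,
$$
|V_{\psi _2}\pi (X)\psi _1|\approx |V_{g'}f|\approx \sqrt P\approx |V_{g'}f'|\approx |V_{\psi _2}\psi _1|.
$$
After a symmetry we may assume that $\psi _1=\psi _2=\phi$. The squared distance between the two ends of this chain is then $2(1-e^{-\pi |X|^2/4})$. Since $\nmm {\pi (X)\phi -\phi}^2=2(1-e^{-\pi |X|^2/2})$, it follows that $f\approx \psi _1$.

In the same way $g\approx \psi _2$, with $\ep =e(f',g)+e(f',g')$. Taking expectations, we get
$$
\Ex \big (2-(S_1\psi _1,\psi _1)-(S_2\psi _2,\psi _2)\big )\le C\delta ,
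$$
which gives the theorem.
\end{proof}

\subsection{Weyl operators of almost maximal norm}

The Weyl operator with symbol $\sigma$ is defined by
$$
(\op ^w(\sigma )g,f)=(\sigma ,W_{f,g}),\qquad W_{f,g}(X)=2^dA_{f,\check g}(2X),\quad \check g(y)=g(-y).
$$
Let $p>2$ and $N_p=2^{1-2/p}(2/p)^{1/p}$. By duality, \eqref{Eq:Lieb} is equivalent to the sharp bound $\nm {\op ^w(\sigma )}{L^2\to L^2}\le N_p^d\nm \sigma {L^{p'}}$. Equality holds on the set $\mathcal G_p$ of the Gaussian symbols $|W_0|^{p-2}W_0$, where $W_0=N_p^{-d}W_{\psi _1,\psi _2}$ and $(\psi _1,\psi _2)$ is a matched pair.

\begin{cor}
Let $2<p<\infty$. There is a constant $c>0$, depending only on $p$, such that
$$
\nm {\op ^w(\sigma )}{L^2\to L^2}\le N_p^d\Big (1-c\inf _{\sigma _0\in \mathcal G_p}\nm {\sigma -\sigma _0}{L^{p'}}^2\Big )
\quad \text{when}\quad \nm \sigma {L^{p'}}=1.
$$
\end{cor}

\begin{proof}
Let $f$ and $g$ be unit vectors and $W=N_p^{-d}W_{f,g}$. Suppose that $(\sigma ,W)=1-\ep$ with $0\le \ep \le \frac 12$. It suffices to show that $\sigma$ is within $C\sqrt \ep$ of $\mathcal G_p$.

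We have $1-\ep \le \nm W{L^p}\le 1$, so $\delta _p(f,\check g)\le C\ep$. By Theorem \ref{Thm:Main} and \eqref{Eq:Lieb}, the function $W_1=W/\nm W{L^p}$ is within $C\sqrt \ep$ in $L^p$ of some $W_0$ as above. Let $\sigma _j=|W_j|^{p-2}W_j$. H{\"o}lder's inequality gives $\nm {\sigma _1-\sigma _0}{L^{p'}}\le C\sqrt \ep$. Pairing with $W_1$ gives $\nm {\sigma +\sigma _1}{L^{p'}}\ge 2-\ep$. Since $L^{p'}$ has a modulus of convexity of order two, we get $\nm {\sigma -\sigma _1}{L^{p'}}\le C\sqrt \ep$, and the corollary follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bec} W. Beckner
\emph{Inequalities in Fourier analysis},
Ann. of Math. \textbf{102} (1975), 159--182.

\bibitem{BiaEgn} G. Bianchi, H. Egnell
\emph{A note on the Sobolev inequality},
J. Funct. Anal. \textbf{100} (1991), 18--24.

\bibitem{BCWW} J. Bri{\"e}t, D. Castro-Silva, M. Walter, F. Witteveen
\emph{Testing bosonic and fermionic Gaussian states with a constant number of copies},
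arXiv:2610.06794.

\bibitem{Car} E. A. Carlen
\emph{Some integral identities and inequalities for entire functions and their application to the coherent state transform},
J. Funct. Anal. \textbf{97} (1991), 231--249.

\bibitem{DEFFL} J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank, M. Loss
\emph{Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence},
Camb. J. Math. \textbf{13} (2025), 359--430.

\bibitem{EisTao} T. Eisner, T. Tao
\emph{Large values of the Gowers--Host--Kra seminorms},
J. Anal. Math. \textbf{117} (2012), 133--186.

\bibitem{ElAMon} A. El Alaoui, A. Montanari
\emph{An information-theoretic view of stochastic localization},
IEEE Trans. Inform. Theory \textbf{68} (2022), 7423--7426.

\bibitem{Eld} R. Eldan
\emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme},
Geom. Funct. Anal. \textbf{23} (2013), 532--569.

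\bibitem{Fei} G. F. Feissner
\emph{Hypercontractive semigroups and Sobolev's inequality},
Trans. Amer. Math. Soc. \textbf{210} (1975), 51--62.

\bibitem{FNT} R. L. Frank, F. Nicola, P. Tilli
\emph{The generalized Wehrl entropy bound in quantitative form},
arXiv:2307.14089.

\bibitem{GGRT} J. G{\'o}mez, A. Guerra, J. P. G. Ramos, P. Tilli
\emph{Stability of the Faber--Krahn inequality for the short-time Fourier transform},
Invent. Math. \textbf{236} (2024), 779--836.

\bibitem{Gro} K. Gr{\"o}chenig
\emph{Foundations of time-frequency analysis},
Birkh{\"a}user, Boston, 2001.

\bibitem{GNS} K. Gr{\"o}chenig, F. Nicola, I. Shafkulovska
\emph{Extremal time-frequency representations for Lieb's uncertainty principle},
arXiv:2612.16844.

\bibitem{GRTU} A. Gumber, N. Rana, J. Toft, R. {\"U}ster
\emph{Pseudo-differential calculi and entropy estimates with Orlicz modulation spaces},
arXiv preprint, 2023.

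\bibitem{Jan} S. Janson
\emph{On complex hypercontractivity},
J. Funct. Anal. \textbf{151} (1997), 270--280.

\bibitem{Leh} J. Lehec
\emph{Short probabilistic proof of the Brascamp--Lieb and Barthe theorems},
Canad. Math. Bull. \textbf{57} (2014), 585--597.

\bibitem{Lie1} E. H. Lieb
\emph{Proof of an entropy conjecture of Wehrl},
Comm. Math. Phys. \textbf{62} (1978), 35--41.

\bibitem{Lie2} E. H. Lieb
\emph{Integral bounds for radar ambiguity functions and Wigner distributions},
J. Math. Phys. \textbf{31} (1990), 594--599.

\bibitem{QiuXio} H. Qiu, X. Xiong
\emph{Noncommutative sharp Hausdorff--Young inequality},
arXiv:2609.10424.

\bibitem{Yag} M. Yaghubi Rad, R. Puig, S. Hassanandani, L. Coffman, J. Eisert, C. Bravo-Prieto, A. A. Mele
\emph{Testing quantum Gaussianity with constant sample complexity},
arXiv:2609.40270.

\end{thebibliography}
\end{document}
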